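\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bG}{\mathbb{G}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\cH}{\mathscr{H}}
\newcommand{\cC}{\mathscr{C}}
\newcommand{\cD}{\mathscr{D}}
\newcommand{\cF}{\mathscr{F}}
\newcommand{\cG}{\mathscr{G}}
\newcommand{\cM}{\mathscr{M}}
\newcommand{\cP}{\mathscr{P}}
\newcommand{\cR}{\mathscr{R}}
\newcommand{\cT}{\mathscr{T}}
\newcommand{\lec}{\lesssim}
\newcommand{\gec}{\gtrsim}
\newcommand{\ve}{\varepsilon}
\newcommand{\ds}{\partial\sigma}
\DeclareMathOperator{\dist}{dist}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
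\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\title{How to take shortcuts with surfaces:\\ light spanners for the Plateau problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\Gamma$ be a compact subset of $\R^d$ of finite $k$-dimensional Hausdorff measure. We construct a compact set $\tilde\Gamma\supset\Gamma$ of comparable measure with the following property: every $(k-1)$-cycle which bounds in $\Gamma$ is spanned by a subset of $\tilde\Gamma$ whose area is at most a constant times the least area needed to span it in $\R^d$. Nothing is assumed about the regularity, density or topology of $\Gamma$. One set $\tilde\Gamma$ serves all cycles and all compact coefficient groups, and the constants depend only on $d$. The case $k=1$ yields the theorem of Jones and of Azzam and Schul that a rectifiable curve lies in a quasiconvex set of comparable length.
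\end{abstract}

\tableofcontents

\section{Statement of main theorem}

We write $\cH^k$ for $k$-dimensional Hausdorff measure, and call it area. We use Reifenberg's formulation of the Plateau problem \cite{Rei}. A $(k-1)$-dimensional \emph{boundary} is a compact set $T\subset\R^d$ together with a \v{C}ech homology class $\tau\in\check H_{k-1}(T;\bG)$, where $\bG$ is any compact abelian group. A compact set \emph{spans} this boundary if it contains $T$ and the inclusion sends $\tau$ to zero. Our result is the following.

\begin{theorem}\label{t:main}
Let $1\le k<d$. There are constants $C_1,C_2$, depending only on $d$, such that for every compact $\Gamma\subset\R^d$ with $\cH^k(\Gamma)<\infty$ there is a compact $\tilde\Gamma\subset\R^d$ satisfying:
\begin{enumerate}
\item[(i)] $\tilde\Gamma\supset\Gamma$.
\item[(ii)] $\cH^k(\tilde\Gamma)\le C_1\cH^k(\Gamma)$.
\item[(iii)] For every compact $R\subset\R^d$ there is a compact $R'\subset\tilde\Gamma$ with
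\[\cH^k(R')\le C_2\,\cH^k(R)\]
which spans every $(k-1)$-dimensional boundary spanned by both $\Gamma$ and $R$.
\end{enumerate}
\end{theorem}

For example, let $\Gamma$ be a topological $2$-sphere of finite area, however crumpled. A closed curve on $\Gamma$ may bound a soap film far smaller than anything it bounds in $\Gamma$. The theorem says that after multiplying the area of $\Gamma$ by a constant, every such curve bounds a piece of the enlarged set which is comparable in area to its soap film.

If $k=1$, $\Gamma$ is connected and $R$ is a segment with endpoints $x,y\in\Gamma$, then (iii) gives a path from $x$ to $y$ in $\tilde\Gamma$ of length at most $C_2|x-y|$. This is the main part of the shortcut theorem, which states that a curve is contained in a quasiconvex set of comparable length. That theorem is due to Jones \cite{Jones} in the plane and to Azzam and Schul \cite{AS} in $\R^d$. We deduce its full statement in Section \ref{s:curves}.

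In computer science a network of this kind is called a light spanner. Light spanners for finite subsets of Euclidean space were constructed in \cite{KK,DN}, among other places. Networks which also contain short Steiner trees or forests are called banyans \cite{RS,BG}; they are an ingredient of fast approximation schemes. Theorem \ref{t:main} is a version of these results, with a constant approximation factor, in which paths are replaced by $k$-dimensional surfaces. Sparse spanners for abstract volumes were considered in \cite{NR}. We know of no earlier bound like (ii) for $k\ge2$, even for polyhedra.

The proof in \cite{AS} pays for its shortcuts with the Analyst's Traveling Salesman Theorem, and it uses the fact that a connected set has definite length in every ball centered on it. For $k\ge2$ there is no such fact. A sphere of small area can have tentacles that come close to every point of the unit cube. Accordingly, the traveling salesman theorems for surfaces \cite{AS2,AV,Villa} control flatness by area under lower bounds imposed at every location and scale, while the version for general sets \cite{Hyde} passes to a superset whose area may be much larger. The same tentacles rule out the most obvious generalization of quasiconvexity.

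\begin{remark}\label{r:lip}
One cannot ask that $\tilde\Gamma$ be Lipschitz $(k-1)$-connected. Let $\Gamma\subset\R^3$ be a sphere of area at most $1$ passing through the vertices of the grid of mesh $\ve$ in the unit cube. Suppose that $\Sigma\supset\Gamma$ is quasiconvex and that Lipschitz loops in $\Sigma$ bound discs in $\Sigma$ with comparable Lipschitz constant. Then the $2$-skeleton of the grid maps into $\Sigma$ with displacement at most $C\ve$. The image of the boundary of a grid cube of side about $10C\ve$ encloses a ball of radius $C\ve$. Hence $\cH^2(\Sigma)\ge c/\ve$, where $c$ depends only on the two constants of $\Sigma$.
\end{remark}

Closest to our proof are the work of David and Semmes on quasiminimal sets \cite{DS}, its use by David \cite{David} and Villa \cite{Villa} to study sets which are topologically stable at all scales, and Young's decomposition of a cycle mod $\nu$ into uniformly rectifiable pieces \cite{Young}. Young's decomposition needs no lower bounds, but it treats one cycle at a time, whereas $\tilde\Gamma$ must be chosen before the boundary is known. In a different direction, Hyde, Villa and Violo \cite{HVV} add bridges to a uniformly rectifiable set to obtain a Poincar\'e inequality. Section \ref{s:outline} says which ideas we have borrowed.

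Two natural strengthenings are not proved here.

\begin{question}
For $k\ge2$, can (iii) be arranged for all boundaries spanned by $\tilde\Gamma$, and not only those spanned by $\Gamma$? Does Theorem \ref{t:main} hold for integral currents, with area counted with multiplicity?
\end{question}

\subsection{Organization}
Section \ref{s:tools} contains notation, the results we quote, and an outline. In Section \ref{s:construct} we build $\tilde\Gamma$ and bound its area. In Section \ref{s:finding} we find the set $R'$, and then return to the case of curves.

\section{Notation and tools}\label{s:tools}

\subsection{Notation}
Put $m=d-k$. We write $a\lec b$ if $a\le Cb$ with $C$ depending only on $d$, and $a\sim b$ if $a\lec b\lec a$. Further dependence is shown by a subscript. The diameter of a set $F$ is $|F|$ and the side of a cube $Q$ is $\ell(Q)$. Balls and cubes are closed unless we say otherwise. The sets $\Gamma$ and $R$ may be assumed nonempty.

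The \emph{cost} of a family $\cF$ of compact sets of positive diameter is
\[\|\cF\|=\sum_{F\in\cF}|F|^k .\]
The family is \emph{$K$-separated} if $\dist(F,F')\ge K\min\{|F|,|F'|\}$ for distinct members, and \emph{separated} if this holds with $K=1$. We use Vitali's selection in the following form. If the diameters in a collection $\cC$ are bounded, then $\cC$ has a $K$-separated subfamily $\cC'$ such that
\begin{equation}\label{e:vitali}
\text{for each $H\in\cC$ there is $H'\in\cC'$ with $|H'|\ge|H|/2$ and $\dist(H,H')\le K|H|$.}
\end{equation}
To get $\cC'$, run through the dyadic ranges of diameters in decreasing order, and each time add a maximal collection that keeps the family $K$-separated.

An \emph{$M$-graph} is the graph of an $M$-Lipschitz map from a $k$-dimensional subspace to its orthogonal complement. The part of an $M$-graph over a $k$-dimensional cube is an \emph{$M$-patch}, and the cube is its \emph{base}. A compact set $H$ with $|H|>0$ is \emph{$M$-good} if, for all $x\in H$ and $0<r\le|H|$,
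\[\cH^k(H\cap B(x,r))\le Mr^k\quad\text{and}\quad \cH^k(H\cap G\cap B(x,r))\ge r^k/M\ \text{ for some $M$-graph $G$.}\]
In the usual terms, $H$ is Ahlfors regular and has big pieces of Lipschitz graphs. An $M$-patch is good with a constant depending on $M$ and $d$.

\subsection{The half-space of balls}
Let $\bH=\R^d\times(0,\infty)$ and let $\pi(x,t)=x$. We identify $\R^d$ with $\R^d\times\{0\}$, and think of $(x,t)$ as the ball $B(x,t)$. Let $\rho$ be the hyperbolic metric on $\bH$. Two points or sets are \emph{near} each other if their $\rho$-distance is $\lec1$. For points $(x,t)$ and $(y,s)$ this means that $s\sim t$ and $|x-y|\lec t$. Areas and Lipschitz constants always refer to the Euclidean metric.

The \emph{curtain} of a compact set $F$ is $\widehat F=F\times(0,|F|]$. Its \emph{top} is $z_F=(x_F,|F|)$, where $x_F$ is any chosen point of $F$. Thus $(x,t)$ is near $\widehat F$ exactly when $\dist(x,F)\lec t\lec|F|$. We write $\widehat\cF$ for the union of the curtains of the members of $\cF$.

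\begin{lemma}\label{l:two}
If $z$ is within $\rho$-distance $a$ of the curtains of two distinct members $G,G'$ of a separated family, and $|G|\le|G'|$, then $\rho(z,z_G)\lec_a1$.
\end{lemma}
\begin{proof}
If $z=(x,t)$, then $t\lec_a|G|\le\dist(G,G')\lec_a t$ and $\dist(x,G)\lec_a t$.
\end{proof}

The boxes $Q\times[\ell(Q),2\ell(Q)]$, with $Q$ a dyadic cube, tile $\bH$. Barycentric subdivision gives a triangulation $\cT$ of $\bH$ in which each simplex lies in a box and each box contains $\lec1$ simplices. The letter $\Delta$ denotes a closed simplex of $\cT$, of any dimension, and $t_\Delta$ is its least height. Simplices have $\rho$-diameter $\lec1$, and a $\rho$-ball of radius $a$ meets $\lec_a1$ of them. In particular, for any family $\cG$,
\begin{equation}\label{e:tops}
\sum\{t_\Delta^k:\ \rho(\Delta,z_G)\le a\text{ for some }G\in\cG\}\lec_a\|\cG\| .
\end{equation}
The $k$-skeleton of a subcomplex $X$ is $X^{(k)}$.

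\subsection{Topology}
We work with \v{C}ech cohomology of compact sets, with coefficients in a discrete abelian group $\bA$; see \cite{ES,Bredon}. It is homotopy invariant, satisfies Alexander duality, and has a natural exact Mayer--Vietoris sequence for any two compact sets. If $\bA$ is the dual of the compact group $\bG$, then $\check H_j(Z;\bG)$ is naturally the character group of $\check H^j(Z;\bA)$.

\begin{lemma}\label{l:cells}
Let $Z'\subset Z$ be compact, and suppose that $D=Z\setminus Z'$ is either
\begin{enumerate}
\item[(a)] a union of open simplices of $\cT$ of dimension greater than $k$, or
\item[(b)] a subset of the $k$-skeleton of a cubical grid which meets each open $k$-cell in a proper, relatively closed subset.
\end{enumerate}
Then restriction from $Z$ to $Z'$ is injective on $\check H^k$ and surjective on $\check H^{k-1}$.
\end{lemma}
\begin{proof}
By the exact sequence of the pair, it suffices to show that the compactly supported group $H^k_c(D)$ vanishes. Filtering by skeleta, it suffices to show this for the intersection of $D$ with each open cell. Now $H^k_c$ vanishes for $\R^j$ with $j>k$, for proper closed subsets of $\R^k$, and for locally compact sets of dimension less than $k$.
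\end{proof}

\subsection{Deformations and quasiminimal sets}
We quote two results from geometric measure theory. The first is the Federer--Fleming projection; see \cite{FF} and \cite[Proposition 3.1 and Chapter 11]{DS}. The subset $Z'$ enters only through the choice of the centers of projection, which is made by averaging against $\cH^k|_{Z'}$.

\begin{theorem}[Federer--Fleming]\label{t:FF}
Fix a cubical grid in $\R^d$, a compact set $Z$ with $\cH^k(Z)<\infty$, and a Borel set $Z'\subset Z$. There is a Lipschitz map $\psi:\R^d\to\R^d$ which is the identity on the $k$-skeleton and outside a bounded set, and which maps $Z$ into the $k$-skeleton. Moreover, for each cube $q$ of the grid,
\[\psi(q)\subset q\qquad\text{and}\qquad \cH^k(\psi(Z'\cap q))\lec\cH^k(Z'\cap q).\]
\end{theorem}

The second is a special case of \cite[Theorem 2.11]{DS}.

\begin{theorem}[David--Semmes]\label{t:DS}
Let $F$ be a finite union of closed $k$-cells of a cubical grid, and let $y\in F$ and $r>0$. Suppose that
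\[\cH^k(F\cap W)\le\Lambda\,\cH^k(\phi(F\cap W)),\qquad W=\{x:\phi(x)\ne x\},\]
for every Lipschitz $\phi:\R^d\to\R^d$ with $W\cup\phi(W)\subset B(y,4r)$. Then there is an $M$-good set $H$ with
\[F\cap B(y,r)\subset H\subset F\cap B(y,3r),\]
where $M$ depends only on $d$ and $\Lambda$.
\end{theorem}

\subsection{Outline}\label{s:outline}
Suppose that $\Gamma$ and $R$ span the same boundary, so that $E=\Gamma\cup R$ carries a $k$-cycle. We fill this cycle in the half-space $\bH$, using only those balls in which $E$ is topologically essential. Tentacles are invisible to this filling at all scales above their own thickness.

The main lemma says that each essential ball contains a good set along which either $\Gamma$ or $R$ has a definite amount of mass. A greedy selection then gives two families of patches whose curtains pass near all the essential balls. The first depends only on $\Gamma$ and costs $\lec\cH^k(\Gamma)$. The second costs $\lec\cH^k(R)$. A stopping time on the second family cuts the filling into a blue part, which belongs to $\Gamma$, and a red part, which belongs to $R$. The interface has area $\lec\cH^k(R)$, and by Mayer--Vietoris it spans the boundary. All possible blue parts lie in one complex determined by $\Gamma$. The $k$-skeleton of that complex has infinite area, but most of it can be flattened onto the patches. Its image is $\tilde\Gamma$, and the image of the interface is $R'$.

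Several ingredients are borrowed. Finding a good set by minimizing a weighted area over grid complexes is the method of \cite{DS}, also used in \cite{David,Villa}. Our reduction to bounded density is a Frostman-type stopping time in the spirit of \cite{AV}. The families of patches play the part of the corona decompositions of \cite{DS1}. Young \cite{Young} also combines such decompositions with a dyadic complex in the half-space. The points particular to this paper are the definition of essential balls by random simplices, the splitting of the corona decomposition of $\Gamma\cup R$ into one part for each set, and the cut between the two parts.

\section{Constructing shortcuts}\label{s:construct}

The construction uses three large constants $M_0$, $M_1$ and $A$. They will be fixed in this order in Section \ref{s:finding}, depending only on $d$, so we suppress dependence on them.

\subsection{Selecting patches}
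Let $\cF$ be a family of compact sets, $Z$ a compact set, and $M\ge1$. Call two sets $F,H$ \emph{adjacent} if $\dist(F,H)\le M\min\{|F|,|H|\}$. An $M$-good set $H$ is an \emph{$M$-candidate} for $(\cF,Z)$ if
\begin{equation}\label{e:candidate}
\dist(H,Z)\le M|H|\qquad\text{and}\qquad |H|^k\le M\sum\{|F|^k:\ F\in\cF\text{ adjacent to }H\}.
\end{equation}

\begin{lemma}\label{l:select}
Let $\cF$ be a family of $M$-good sets with $\|\cF\|<\infty$, and let $Z$ be compact. There is a separated family $\cG$ of $M$-patches such that:
\begin{enumerate}
\item[(a)] $\|\cG\|\lec_M\|\cF\|$;
\item[(b)] $\dist(G,Z)\lec_M|G|$ for all $G\in\cG$;
\item[(c)] $\rho(z_H,\widehat\cG)\lec_M1$ for every $M$-candidate $H$ for $(\cF,Z)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Constants in this proof may depend on $M$. Let $\cC$ consist of the candidates which are not adjacent to any member of $\cF$ of equal or larger diameter. The top of any other candidate is near $\widehat\cF$. The diameters in $\cC$ are bounded, by \eqref{e:candidate}. Choose a $(2M+2)$-separated subfamily $\cC'$ as in \eqref{e:vitali}. If $F\in\cF$ is adjacent to both $H$ and $H'$ in $\cC'$, then
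\[\dist(H,H')\le(2M+1)|F|\le(2M+1)\min\{|H|,|H'|\},\]
so $H=H'$. Summing \eqref{e:candidate} therefore gives $\|\cC'\|\le M\|\cF\|$. Put $\cF'=\cF\cup\cC'$. The top of every candidate is near $\widehat{\cF'}$, and the union $Y$ of the members of $\cF'$ has $\cH^k(Y)\lec\|\cF\|$.

The members of $\cF'$ are $M$-good. So for each $(x,r)\in\widehat{\cF'}$ there is an $M$-patch $G_{x,r}$ meeting $B(x,r)$, with $|G_{x,r}|\sim r$ and $\cH^k(G_{x,r}\cap Y)\gec r^k$. Choose a separated subfamily $\cG$ of these patches as in \eqref{e:vitali}. Its members are disjoint, so $\|\cG\|\lec\cH^k(Y)$. This is (a). Every point of $\widehat{\cF'}$ is near $\widehat\cG$, which gives (c).

Finally, if the top of a candidate is near $\widehat G$, then $\dist(G,Z)\lec|G|$ by the first part of \eqref{e:candidate}. We obtain (b) by discarding the patches that are not needed for (c).
\end{proof}

A family of finite cost has only finitely many members above any given diameter. Hence (a) and (b) imply that $Z\cup\bigcup_{G\in\cG}G$ is compact.

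\subsection{Dense cubes}

\begin{lemma}\label{l:frostman}
Let $Z$ be compact with $\cH^k(Z)<\infty$, and let $n\ge1$. There is a finite family $\cD_n(Z)$ of dyadic cubes, each meeting $Z$, such that:
\begin{enumerate}
\item[(a)] the members of side at most $1/n$ cover $Z$;
\item[(b)] $\sum_{Q\in\cD_n(Z)}\ell(Q)^k\lec\cH^k(Z)+1/n$;
\item[(c)] for every dyadic cube $Q_0$, the maximal cubes among the members contained in $Q_0$ satisfy $\sum\ell(Q)^k\le2\ell(Q_0)^k$.
\end{enumerate}
\end{lemma}
\begin{proof}
Start with a finite cover of $Z$ by nonoverlapping dyadic cubes which meet $Z$, have side at most $1/n$, and satisfy (b). Go through the larger dyadic scales in increasing order, starting from the smallest side in this cover. Add a cube $Q_0$ to the family whenever it violates (c). Each addition lowers the sum of $\ell(Q)^k$ over the maximal cubes of the whole family by at least $\ell(Q_0)^k$. So the added cubes contribute no more to (b) than the original ones, and the process stops.
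\end{proof}

Choose a $k$-dimensional face $F_Q$ of each cube $Q$, and put $\cF_n(Z)=\{F_Q:Q\in\cD_n(Z)\}$. These faces are $M_0$-good if $M_0$ is large. We now let $n\to\infty$.

\begin{lemma}\label{l:limit}
Let $Z$ be compact with $\cH^k(Z)<\infty$, and let $S\subset\mathbb N$ be infinite. There are an infinite $S'\subset S$ and a separated family $\cP$ of $M_0$-patches such that:
\begin{enumerate}
\item[(a)] $\|\cP\|\lec\cH^k(Z)$, and $Z\cup\bigcup_{G\in\cP}G$ is compact;
\item[(b)] if, for infinitely many $n\in S'$, the point $z$ is within $\rho$-distance $a$ of the top of an $M_0$-candidate for $(\cF_n(Z),Z)$, then $\rho(z,\widehat\cP)\lec a+1$.
\end{enumerate}
\end{lemma}
\begin{proof}
Apply Lemma \ref{l:select} to $(\cF_n(Z),Z)$ with $M=M_0$. List the resulting patches as $G_{n,1},G_{n,2},\dots$ in order of decreasing diameter, filling out a finite list with single points of $Z$. Then
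\begin{equation}\label{e:index}
|G_{n,i}|^k\lec(\cH^k(Z)+1)/i ,
\end{equation}
and all these sets lie in one bounded region. By Arzel\`a--Ascoli and a diagonal argument, there is $S'\subset S$ along which each $G_{n,i}$ converges in the Hausdorff metric to an $M_0$-patch or to a point. Let $\cP$ consist of the limits which are patches. Separation and Lemma \ref{l:select}(b) pass to the limit. Fatou's lemma bounds the cost, and (a) follows.

In the situation of (b), for infinitely many $n\in S'$ there is an index $i$ with $\rho(z,\widehat{G_{n,i}})\lec a+1$. These patches have diameters bounded below, so by \eqref{e:index} one index occurs infinitely often. Now pass to the limit.
\end{proof}

\subsection{The bridges}
Apply Lemma \ref{l:limit} to $\Gamma$ and $S=\mathbb N$. Call the resulting set of integers $S_\Gamma$ and the resulting family $\cP$. Put
\[\Gamma_0=\Gamma\cup\bigcup_{G\in\cP}G .\]
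Next apply Lemma \ref{l:select} to $(\cP,\Gamma_0)$ with $M=M_1$, where $M_1$ is so large that $M_0$-patches are $M_1$-good. Call the resulting family $\cG$, and put
\[\Gamma_1=\Gamma_0\cup\bigcup_{G\in\cG}G .\]
This set is compact, and
\begin{equation}\label{e:cost}
\cH^k(\Gamma_1)+\|\cG\|\lec\cH^k(\Gamma).
\end{equation}

Let $X$ be the union of the simplices $\Delta$ with $\rho(\Delta,\widehat\cG)\le A$. It is bounded, and $\dist(x,\Gamma_1)\lec t$ for $(x,t)\in X$. Hence $\Gamma_1\cup X$ and $\Gamma_1\cup X^{(k)}$ are compact.

\begin{lemma}\label{l:psi}
There is a continuous map $\Psi:\Gamma_1\cup X\to\R^d$ such that:
\begin{enumerate}
\item[(a)] $\Psi$ is the identity on $\Gamma_1$;
\item[(b)] $\Psi$ has Lipschitz constant $\lec1$ on each simplex of $X$;
\item[(c)] each simplex of $X$ is either mapped into $\Gamma_1$ or is near the top of a member of $\cG$.
\end{enumerate}
\end{lemma}
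\begin{proof}
For $G\in\cG$, let $p_G:\R^d\to G$ be the map which takes the nearest point of the base of $G$ and lifts it to $G$. This is a retraction with Lipschitz constant $\lec1$, so $|p_G(x)-x|\lec\dist(x,G)$.

There is $a\lec1$ such that each simplex of $X$ lies entirely within $\rho$-distance $a$ of a single curtain. Let $Z$ be the set of tops of members of $\cG$. By Lemma \ref{l:two} there is $a'\lec1$ such that any point within distance $a$ of two curtains is within distance $a'$ of $Z$. Set
\[\chi(z)=\min\{1,\max\{0,\rho(z,Z)-a'\}\}.\]
If $z=(x,t)\in X$ and $\chi(z)>0$, then exactly one $G\in\cG$ has $\rho(z,\widehat G)\le a$, and we define
\[\Psi(z)=x+\chi(z)\,(p_G(x)-x).\]
At all other points of $\Gamma_1\cup X$ put $\Psi=\pi$.

On a given simplex $\Delta$ the displayed formula holds with a single $G$. There $\chi$ has Lipschitz constant $\lec1/t_\Delta$ and $|p_G(x)-x|\lec t_\Delta$. This gives (b). It also gives $|\Psi(x,t)-x|\lec t$, and hence continuity at the points of $\Gamma_1$. If $\chi\equiv1$ on $\Delta$, then $\Psi(\Delta)\subset G$. Otherwise $\rho(\Delta,Z)\le a'+1$.
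\end{proof}

\subsection{Estimating the total area}
Define
\[\tilde\Gamma=\Psi(\Gamma_1\cup X^{(k)}).\]
This is a compact set containing $\Gamma$. By Lemma \ref{l:psi}(b), the image of a simplex $\Delta$ of $X^{(k)}$ has area $\lec t_\Delta^k$. So Lemma \ref{l:psi}(c), \eqref{e:tops} and \eqref{e:cost} give
\[\cH^k(\tilde\Gamma)\lec\cH^k(\Gamma_1)+\|\cG\|\lec\cH^k(\Gamma).\]
This proves (i) and (ii) of Theorem \ref{t:main}.

\section{Surface finding: the shortcuts suffice}\label{s:finding}

We turn to (iii). If $\cH^k(R)=\infty$ we may take $R'=\Gamma$. So assume that $\cH^k(R)<\infty$, and put $E=\Gamma\cup R$.

\subsection{Essential balls}
A \emph{random simplex} in $B(x,t)$ is an $m$-simplex $\sigma=[\xi_0,\dots,\xi_m]$ whose vertices are independent and uniformly distributed in $B(x,t)$. For any compact set $Q$,
\begin{equation}\label{e:prob}
\bP(\sigma\cap Q\ne\emptyset)\lec(|Q|/t)^k,\qquad \bP(\ds\cap Q\ne\emptyset)\lec(|Q|/t)^{k+1}.
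\end{equation}
To see this, assume $|Q|\le t$ and use $\xi_0$ and the differences $\xi_i-\xi_0$ as variables. For fixed differences, the values of $\xi_0$ in question lie within $|Q|$ of a fixed $m$-simplex, or of its boundary. These sets have volume $\lec t^m|Q|^k$ and $\lec t^{m-1}|Q|^{k+1}$. Since $\cH^{k+1}(E)=0$, it follows that $\ds$ almost surely misses $E$.

Let $p=p(d)>0$ be a small constant, chosen in the proof of Lemma \ref{l:fill}. Call $(x,t)\in\bH$ \emph{essential} if, with probability at least $p$, the integral cycle $\ds$ does not bound in $\R^d\setminus E$. Put $C_0=2+\sqrt d$. Let $N$ be the union of the simplices of $\cT$ within $\rho$-distance $\log C_0$ of an essential point, and let
\[\Omega=E\cup N .\]

If $\ds$ does not bound in $\R^d\setminus E$, then $\sigma$ meets $E$. So \eqref{e:prob} gives a constant $1\le A_1\lec1$ such that, for every cover $\cM$ of $E$ by cubes,
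\begin{equation}\label{e:content}
s^k\le A_1\sum\{\ell(Q)^k:\ Q\in\cM,\ \dist(y,Q)\le A_1s\}\qquad\text{for all }(y,s)\in N .
\end{equation}
In particular $\dist(y,E)\lec s\lec|E|$ on $N$, and $\Omega$ is compact. The next lemma says that every $k$-cycle of $E$ bounds in $\Omega$.

\begin{lemma}\label{l:fill}
If $p$ is small enough, the restriction $\check H^k(\Omega;\bA)\to\check H^k(E;\bA)$ is zero for every $\bA$.
\end{lemma}
\begin{proof}
By Alexander duality in $\R^{d+1}$, we must show that every polyhedral $m$-cycle $c$ in $\R^{d+1}\setminus\Omega$, with coefficients in $\bA$, bounds in $\R^{d+1}\setminus E$. The latter set is the union of the two contractible open sets
\[U_\pm=\{(x,t):\pm t>0\}\cup\pi^{-1}(\R^d\setminus E),\]
whose intersection is $\pi^{-1}(\R^d\setminus E)$. Take $\ve>0$ much smaller than the distance from the support of $c$ to $E$. After subdividing, let $c_+$ be the part of $c$ in $\{t\ge\ve\}$. Then $c_+$ lies in $U_+$, $c-c_+$ lies in $U_-$, and $\partial c_+$ lies at height $\ve$. By Mayer--Vietoris, it suffices to show that $\pi_\#\partial c_+$ bounds in $\R^d\setminus E$.

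After a further subdivision, there is a simplicial map $g$ from the support of $c_+$ to $\cT$ which sends each point into the smallest simplex containing it. That simplex is not contained in $N$. So we may write $g_\#c_+=\sum a_\Delta\Delta$, a finite sum over $m$-simplices at $\rho$-distance more than $\log C_0$ from every essential point.

For each vertex $v=(x_v,t_v)$ in the image of $g$, choose a point $f(v)\in B(x_v,t_v)$, uniformly and independently. Extend $f$ affinely over simplices. Say that a simplex $\Delta$ in our sum \emph{fails} unless $f_\#\partial\Delta$ lies in $\R^d\setminus E$ and bounds there. If $(x,t)$ is a vertex of $\Delta$, then the balls attached to the vertices of $\Delta$ lie in $B(x,C_0t)$ and have radius at least $t/2$. The point $(x,C_0t)$ is not essential. Hence $\Delta$ fails with probability $\lec p$.

The failure of $\Delta$ depends only on the values of $f$ at its vertices, and $\Delta$ shares a vertex with $\lec1$ other simplices. The Lov\'asz Local Lemma \cite{EL} says that finitely many events can all be avoided if each has probability at most $1/(4D)$ and is independent of the collection of all but $D$ of the others. So if $p$ is small, there is an $f$ for which no simplex fails. For this $f$, the cycle
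\[(f\circ g)_\#\partial c_+=\sum a_\Delta\,f_\#\partial\Delta\]
bounds in $\R^d\setminus E$. On the support of $\partial c_+$ we have $|f\circ g-\pi|\lec\ve$, so this cycle is homologous in $\R^d\setminus E$ to $\pi_\#\partial c_+$.
\end{proof}

\subsection{Main lemma}

\begin{lemma}[Main lemma]\label{l:main}
If $M_0=M_0(d)$ is large enough, the following holds. Let $z$ be essential. For all sufficiently large $n$, the point $z$ is near the top of a set which is an $M_0$-candidate for $(\cF_n(\Gamma),\Gamma)$ or for $(\cF_n(R),R)$.
\end{lemma}

We first record how this is used. Apply Lemma \ref{l:limit} to $R$ and $S=S_\Gamma$, and call the resulting family $\cR$. Then $R_0=R\cup\bigcup_{G\in\cR}G$ is compact, and
\begin{equation}\label{e:Rcost}
\cH^k(R_0)+\|\cR\|\lec\cH^k(R).
\end{equation}
For a given essential point, one of the two alternatives in Lemma \ref{l:main} holds for infinitely many $n$ in the subset of $S_\Gamma$ just obtained. So Lemma \ref{l:limit}(b) gives the following.

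\begin{corollary}\label{c:cover}
There is $A_2\lec1$ such that $\rho(\Delta,\widehat\cP\cup\widehat\cR)\le A_2$ for every simplex $\Delta$ of $N$.
\end{corollary}

\subsection{Proof of main lemma}
Put $\kappa=1/(4(A_1+\sqrt d))$, so that $\kappa\le1/8$. Let $\delta>0$ be small, depending only on $d$. Implicit constants in this proof do not depend on $\delta$ unless indicated. After a translation and a dilation, applied to the dyadic cubes and to $\cT$ as well, we may assume that $z=(0,1)$. Let $U=(-2,2)^d$. Take $n$ so large that the cubes in Lemma \ref{l:frostman}(a) now have side at most $\delta$.

Suppose that a cube $Q$ of $\cD_n(\Gamma)$ or $\cD_n(R)$, with $\delta<\ell(Q)\le1$, meets $2U$. Then $F_Q$ is the required candidate, provided $M_0$ is large. From now on we assume that there is no such cube.

From each of the two families take the maximal cubes among those of side at most $\delta$. Let $\cM$ be the disjoint union of these two collections. It covers $E$. Apply Lemma \ref{l:frostman}(c) to the dyadic cubes of side in $(\frac12,1]$ which meet $2U$. By the assumption just made, this gives
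\begin{equation}\label{e:bounded}
\sum\{\ell(Q)^k:\ Q\in\cM,\ Q\cap2U\ne\emptyset\}\lec1 .
\end{equation}

\subsubsection{Choosing a linked sphere}
Let $\sigma$ be a random simplex in $B(0,1)$, and set
\[w(s)=\sum\{\ell(Q)^k:\ Q\in\cM,\ \dist(Q,\ds)\le s\}.\]
By \eqref{e:prob} and \eqref{e:bounded}, the probability that $\dist(Q,\ds)\le\ell(Q)$ for some $Q\in\cM$ is $\lec\delta$. Outside this event, only cubes of side at most $s$ contribute to $w(s)$. For $s\le\sqrt\delta$, the expected contribution of such cubes is $\lec s^{k+1}$. So it exceeds $s^{k+1/2}$ with probability $\lec s^{1/2}$. The sum of these probabilities over $s=2^{-j}\sqrt\delta$, $j\ge0$, is $\lec\delta^{1/4}$.

Since $z$ is essential, for small $\delta$ we can therefore fix a nondegenerate $\sigma$ such that $\ds$ misses $E$, does not bound in $\R^d\setminus E$, and satisfies
\begin{equation}\label{e:w}
w(s)\lec s^{k+1/2}\qquad\text{for }0<s\le\sqrt\delta .
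\end{equation}
It follows that
\begin{equation}\label{e:away}
\dist(y,\ds)>s/\kappa\qquad\text{whenever $(y,s)\in N$ and $s\le2\delta$.}
\end{equation}
Otherwise \eqref{e:content} and \eqref{e:w} would give $s^k\le A_1w((A_1+1/\kappa)s)\lec s^{k+1/2}$, which is false for small $\delta$.

Let $\bS^d=\R^d\cup\{\infty\}$, and let $u$ generate $H^k(\bS^d\setminus\ds;\mathbb Z)\cong\mathbb Z$. Say that a compact set $Z\subset\bS^d\setminus\ds$ \emph{links} if $u|_Z\ne0$. By Alexander duality, this happens exactly when $\ds$ does not bound in $\bS^d\setminus Z$. As $m-1\le d-2$, the point at infinity makes no difference, and so $E$ links. If a set links, then so does its image under any map homotopic to the inclusion within $\bS^d\setminus\ds$.

\subsubsection{A linking polyhedron of bounded area}
Define a $\kappa$-Lipschitz function $h:\R^d\to[0,\delta]$ by
\[h(y)=\max\Big\{0,\ \ \delta-\kappa\dist(y,\ds),\ \ \max_{Q\in\cM}\big(\ell(Q)-\kappa\dist(y,Q)\big)\Big\}.\]
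It is positive on $E$. So its graph meets $\Omega$ in a compact subset of $N$. Let $Y$ be the union of the finitely many simplices of $N$ which meet the graph, and put
\[P=\pi(Y^{(k)}).\]
In each of these simplices $\Delta$ choose a point $(y_\Delta,s_\Delta)$ with $s_\Delta=h(y_\Delta)$. Then $|\pi(\Delta)|\le\sqrt d\,s_\Delta$, and $Y$ lies at heights at most $2\delta$.

\medskip\noindent\textbf{Claim 1.} \emph{The set $P$ has the following properties.
\begin{enumerate}
\item[(a)] $\dist(P,\ds)\ge\delta$, and $P$ links.
\item[(b)] $\cH^k(P\cap Z)\lec\sum\{\ell(Q)^k:Q\in\cM,\ \dist(Q,Z)\le\delta/\kappa\}$ for every set $Z$.
\item[(c)] If $y\in P$ and $\dist(y,\ds)\ge2\delta/\kappa$, then $\dist(y,Q)\le2\ell(Q)/\kappa$ for some $Q\in\cM$.
\end{enumerate}}

\begin{proof}
(a) If $\dist(y_\Delta,\ds)\le\delta/(2\kappa)$, then $s_\Delta\ge\delta/2$, which contradicts \eqref{e:away}. Hence $\dist(P,\ds)\ge\delta/(2\kappa)-\sqrt d\,\delta\ge\delta$.

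Let $\Omega_-$ and $\Omega_+$ be the parts of $\Omega$ where $s\le h(y)$ and $s\ge h(y)$. By \eqref{e:away}, the class $\pi^*u$ is defined on $\Omega_-\cup Y$. Suppose that it vanished on $\Omega_-\cap\Omega_+$. By Mayer--Vietoris, there would be a class on $\Omega$ restricting to $\pi^*u$ on $\Omega_-$ and to $0$ on $\Omega_+$. Its restriction to $E$ would be $u|_E\ne0$, contrary to Lemma \ref{l:fill}. So $\pi^*u$ is nonzero on $\Omega_-\cap\Omega_+$, and hence on $Y$. By Lemma \ref{l:cells}(a) it is nonzero on $Y^{(k)}$. Thus $P$ links.

(b) The projection of the $k$-skeleton of $\Delta$ has area $\lec s_\Delta^k$. Using \eqref{e:content}, charge this amount to the cubes $Q\in\cM$ with $\dist(y_\Delta,Q)\le A_1s_\Delta$. If $\pi(\Delta)$ meets $Z$, these cubes are within $\delta/\kappa$ of $Z$. It remains to check that each cube is charged $\lec1$ times.

If $\Delta$ charges $Q$, then $s_\Delta=h(y_\Delta)\ge\ell(Q)-\kappa A_1s_\Delta$, so $\ell(Q)\le2s_\Delta$. The center $c_Q$ of $Q$ is therefore within $(A_1+\sqrt d)s_\Delta=s_\Delta/(4\kappa)$ of $y_\Delta$, and $|h(c_Q)-s_\Delta|\le s_\Delta/4$. So $\Delta$ is near the point $(c_Q,h(c_Q))$, which depends only on $Q$.

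(c) Let $y\in\pi(\Delta)$. Then $\dist(y_\Delta,\ds)\ge\delta/\kappa$, so $0<s_\Delta=\ell(Q)-\kappa\dist(y_\Delta,Q)$ for some $Q$. Hence $\dist(y,Q)\le\ell(Q)/\kappa+\sqrt d\,\ell(Q)$.
\end{proof}

\subsubsection{Minimizing a weighted area}
Take the grid with vertices $\eta\mathbb Z^d$, where $1/\eta$ is an integer and $\sqrt d\,\eta<\frac14\min_{Q\in\cM}\ell(Q)$. In particular $\sqrt d\,\eta<\delta/4$. The set $O=\bS^d\setminus U$ consists of grid cubes and the point $\infty$. Call $F$ \emph{admissible} if it is a union of closed $k$-cells of the grid, none contained in $O$, such that $\dist(F,\ds)\ge\delta/4$ and $F\cup O$ links. There are finitely many admissible sets.

They can be produced as follows. Let $Z\subset\R^d$ be compact and of finite area, with $\dist(Z,\ds)\ge\delta/4$, and suppose that $Z\cup O$ links. Suppose also that the points of $Z$ off the $k$-skeleton are at distance at least $\delta/2$ from $\ds$. Take $\psi$ from Theorem \ref{t:FF}, and let $[Z]$ be the union of the closed $k$-cells contained in $\psi(Z)$ but not in $O$. The straight-line homotopy from the identity to $\psi$ keeps $O$ inside $O$, and keeps $Z$ at distance at least $\delta/4$ from $\ds$. So $\psi(Z)\cup O$ links. By Lemma \ref{l:cells}(b), $[Z]$ is admissible.

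Let $F_0=[P]$, taking $Z'=P$ in Theorem \ref{t:FF}. Let $V=\{y:\dist(y,\ds)\le3\delta/\kappa\}$. Claim 1(b), \eqref{e:bounded} and \eqref{e:w} give
\begin{equation}\label{e:F0}
\cH^k(F_0)\lec1,\qquad \cH^k(F_0\cap V)\lec w(5\delta/\kappa)\lec\delta^{k+1/2}.
\end{equation}
Claim 1(c) gives
\begin{equation}\label{e:shadow}
F_0\setminus V\subset\bigcup_{Q\in\cM}\{y:\dist(y,Q)\le3\ell(Q)/\kappa\}.
\end{equation}

Put $\lambda=\delta^{-k-1}$, and choose an admissible $F$ which minimizes
\[\cH^k(F\cap F_0)+\lambda\,\cH^k(F\setminus F_0).\]
Comparison with $F_0$ shows that $\cH^k(F\setminus F_0)\lec\delta^{k+1}$.

The set $F$ meets $\sigma+v$ whenever $|v|<\delta/4$. Otherwise $\ds$ would bound, in $U\setminus F$, the chain formed by $\sigma+v$ and the prism from $\ds$ to $\ds+v$. Projecting onto the $k$-plane orthogonal to $\sigma$, we get $\cH^k(F\cap B(0,\frac32))\gec\delta^k$. Together with \eqref{e:F0}, these estimates show that for small $\delta$ the set
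\[F_1=\big(F\cap F_0\cap B(0,\tfrac32)\big)\setminus V\]
has area $\gec\delta^k$. Choose $y\in F_1$ with
\begin{equation}\label{e:F1}
\cH^k(F_1\cap B(y,\delta))\gec\delta^{k+d}.
\end{equation}
For small $\delta$ the ball $B=B(y,4\delta)$ lies in $U$. Since $y\notin V$, it is at distance more than $\delta$ from $\ds$. We now fix $\delta$.

\medskip\noindent\textbf{Claim 2.} \emph{The set $F$ satisfies the hypothesis of Theorem \ref{t:DS} at $y$, with $r=\delta$ and $\Lambda\lec\lambda$.}

\begin{proof}
Let $\phi$ be Lipschitz with $W\cup\phi(W)\subset B$. The straight-line homotopy from the identity to $\phi$ moves points only within $B$, so $\phi(F)\cup O$ links. Let $F'=[\phi(F)]$, taking $Z'=\phi(F\cap W)$ in Theorem \ref{t:FF}. Then $F'$ is admissible. Since $\psi$ fixes the $k$-skeleton,
\[F'\subset(F\setminus W)\cup\psi(Z').\]
So the disjoint sets $F'\setminus F$ and $F'\cap F\cap W$ both lie in $\psi(Z')$. The weights are between $1$ and $\lambda$, so minimality gives $\cH^k(F\setminus F')\le\lambda\cH^k(F'\setminus F)$. Therefore
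\[\cH^k(F\cap W)\le\cH^k(F\setminus F')+\cH^k(F'\cap F\cap W)\le\lambda\,\cH^k(\psi(Z'))\lec\lambda\,\cH^k(\phi(F\cap W)).\qedhere\]
\end{proof}

\subsubsection{The candidate}
Theorem \ref{t:DS} gives a good set $H$ with $F\cap B(y,\delta)\subset H\subset B$. Its constant depends only on $d$ and $\delta$. By \eqref{e:F1} we have $|H|\sim_\delta1$, so $\rho(z,z_H)\lec_\delta1$.

By \eqref{e:shadow}, the set $F_1\cap B(y,\delta)\subset H$ is covered by the $3\ell(Q)/\kappa$-neighborhoods of the cubes $Q\in\cM$. Each of these neighborhoods meets $H$ in area $\lec_\delta\ell(Q)^k$. Hence
\[\sum\{\ell(Q)^k:\ Q\in\cM,\ \dist(Q,H)\le3\ell(Q)/\kappa\}\gec_\delta1 .\]
At least half of this sum comes from $\cD_n(Z)$, where $Z$ is one of $\Gamma$ and $R$. Each cube in that half meets $Z$, and satisfies
\[\dist(F_Q,H)\lec\ell(Q)\lec_\delta\min\{|F_Q|,|H|\}.\]
So $H$ is an $M_0$-candidate for $(\cF_n(Z),Z)$ if $M_0$ is large in terms of $d$ and $\delta$. This fixes $M_0$ and proves Lemma \ref{l:main}. \qed

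\subsection{Cutting the filling in two}

\begin{lemma}\label{l:cut}
If $M_1$ and then $A$ are large enough, depending only on $d$, then $N$ is the union of two subcomplexes $N_1,N_2$ such that:
\begin{enumerate}
\item[(a)] $N_1\subset X$;
\item[(b)] every point of $N_2$ is near $\widehat\cR$;
\item[(c)] $\sum_{\Delta\subset N_1\cap N_2}t_\Delta^k\lec\|\cR\|$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $G\in\cR$ have base $I_0$. For a dyadic subcube $I$ of $I_0$, let $G_I$ be the part of $G$ over $I$, and let $z_I$ be its top. Then $|G_I|\sim\ell(I)$, and each point of $\widehat G$ is near some $z_I$.

If a simplex $\Delta$ of $N$ has $\rho(\Delta,\widehat\cR)\le A_2$, \emph{label} it with a pair $(G,I)$ such that $z_I$ is near $\Delta$. Each label is used $\lec1$ times. By Corollary \ref{c:cover}, the unlabeled simplices of $N$ are near $\widehat\cP$. So there is $A_3\lec1$ such that
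\begin{equation}\label{e:marked}
\rho(z_I,\widehat\cP)\le A_3
\end{equation}
whenever a simplex labeled $(G,I)$ meets an unlabeled simplex of $N$.

Call any cube $I$ satisfying \eqref{e:marked} \emph{marked}. Call $I$ \emph{rich} if at least half of its volume is covered by marked cubes $I'\subseteq I$. Color the cubes from the top down, regarding the parent of $I_0$ as red:
\begin{quote}
$I$ is blue if it is marked, or if it is rich and its parent is blue. Otherwise $I$ is red.
\end{quote}
All blue cubes are rich. Give each labeled simplex the color of its cube, and color the unlabeled simplices blue. Let $N_1$ be the union of the blue simplices and $N_2$ the union of the red ones. Then (b) is clear.

\medskip\noindent\emph{Proof of (a).} Let $I$ be rich. For each marked $I'\subseteq I$ there is $F\in\cP$ with
\[\dist(G_{I'},F)\lec\ell(I')\lec|F| .\]
In particular $\dist(G_I,F)\lec\min\{|F|,|G_I|\}$. The cubes $I'$ which lead to a given $F$ all lie in a set of diameter $\lec|F|$, so their union has volume $\lec|F|^k$. Since $I$ is rich, the sum of $|F|^k$ over the distinct patches $F$ that occur is $\gec|G_I|^k$. So $G_I$ is an $M_1$-candidate for $(\cP,\Gamma_0)$, if $M_1$ is large.

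The part of a member of $\cP$ over a subcube of its base is also such a candidate, and every point of $\widehat\cP$ is near the top of one of these. Thus every blue simplex, labeled or not, is near the top of an $M_1$-candidate for $(\cP,\Gamma_0)$. By Lemma \ref{l:select}(c) it is near $\widehat\cG$. This gives (a) if $A$ is large. Neither $M_1$ nor $A$ depends on $\Gamma$ or $R$.

\medskip\noindent\emph{Proof of (c).} Call a cube a \emph{switch} if its color differs from that of its parent. A blue switch is marked, and a red switch is not rich. So the maximal switches strictly inside a red switch, being blue, cover less than half of it. Successive generations of switches alternate in color, and each generation is nonoverlapping. Hence, for each $G\in\cR$,
\begin{equation}\label{e:switch}
\sum_{J\text{ a switch}}\ell(J)^k\le4\,\ell(I_0)^k\le4|G|^k .
\end{equation}

Every simplex of $N_1\cap N_2$ is a common face of a red and a blue simplex. So it suffices to bound the sum of $t_\Delta^k\sim t_{\Delta'}^k$ over the pairs $\Delta,\Delta'$ of different colors which meet. Both members of such a pair are labeled, because a labeled simplex meeting an unlabeled one has a marked cube and is blue. Let the labels be $(G,I)$ and $(G',I')$.

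If $G\ne G'$, then $\Delta$ is near the top of $G$ or of $G'$, by Lemma \ref{l:two}. By \eqref{e:tops}, these pairs contribute $\lec\|\cR\|$.

If $G=G'$, then $\ell(I)\sim\ell(I')\sim t_\Delta$ and $\dist(I,I')\lec\ell(I)$. The color of a cube is determined by the parity of the number of switches containing it. So some switch $J$ contains exactly one of $I$ and $I'$, say $I$. Then $\dist(I,\partial J)\lec\ell(I)$. For a given $J$, there are $\lec2^{j(k-1)}$ such cubes $I$ of side $2^{-j}\ell(J)$, and each arises from $\lec1$ pairs. The pairs belonging to $J$ therefore contribute
\[\lec\sum_{j\ge0}2^{j(k-1)}\big(2^{-j}\ell(J)\big)^k=2\,\ell(J)^k .\]
Now sum over $J$, using \eqref{e:switch}, and over $G\in\cR$.
\end{proof}

\subsection{Putting it all together}
The points of $\R^d$ at which $N_1$ accumulates lie in $E\cap\Gamma_1$, by Lemma \ref{l:cut}(a). Those at which $N_2$ accumulates lie in $E\cap R_0$, by Lemma \ref{l:cut}(b). So the sets
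\[\Omega_1=(E\cap\Gamma_1)\cup N_1,\qquad \Omega_2=(E\cap R_0)\cup N_2\]
are compact. They satisfy $\Gamma\subset\Omega_1$, $R\subset\Omega_2$ and $\Omega_1\cup\Omega_2=\Omega$. Define
\[K=(E\cap\Gamma_1\cap R_0)\cup(N_1\cap N_2)^{(k)},\qquad R'=\Psi(K).\]
The set $K$ is a compact subset of $\Gamma_1\cup X^{(k)}$ and contains $\Gamma\cap R$. Hence $R'$ is compact and $\Gamma\cap R\subset R'\subset\tilde\Gamma$. By Lemma \ref{l:psi}, Lemma \ref{l:cut}(c) and \eqref{e:Rcost},
\[\cH^k(R')\lec\cH^k(R_0)+\|\cR\|\lec\cH^k(R).\]

It remains to check that $R'$ spans every boundary $(T,\tau)$ spanned by both $\Gamma$ and $R$. Replacing $\tau$ by its image, we may assume that $T=\Gamma\cap R$. Use cohomology with coefficients in the dual of $\bG$, and let $\alpha\in\check H^{k-1}(R')$. By Lemma \ref{l:cells}(a), the class $\Psi^*\alpha$ on $K$ extends to a class $\beta\in\check H^{k-1}(\Omega_1\cap\Omega_2)$. Since $\Psi$ fixes $T$, we have $\beta|_T=\alpha|_T$. The Mayer--Vietoris maps form a commutative square
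\[
\begin{array}{ccc}
\check H^{k-1}(\Omega_1\cap\Omega_2)&\longrightarrow&\check H^k(\Omega)\\
\downarrow&&\downarrow\\
\check H^{k-1}(\Gamma\cap R)&\longrightarrow&\check H^k(E),
\end{array}
\]
in which the right-hand arrow is zero by Lemma \ref{l:fill}. So $\alpha|_T$ is in the kernel of the bottom arrow. By exactness,
\[\alpha|_T=\alpha_1|_T+\alpha_2|_T\qquad\text{for some }\alpha_1\in\check H^{k-1}(\Gamma),\ \alpha_2\in\check H^{k-1}(R).\]
Both terms pair to zero with $\tau$, because $\tau$ vanishes in $\Gamma$ and in $R$. Thus the image of $\tau$ in $\check H_{k-1}(R';\bG)$ pairs to zero with every $\alpha$, and so it is zero. This completes the proof of Theorem \ref{t:main}. \qed

\subsection{The case of curves}\label{s:curves}
When $k=1$, little more is needed to make the new points well connected too. The use of a Whitney grid for this purpose follows \cite{AS}.

\begin{corollary}[\cite{Jones,AS}]
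Every compact connected $\Gamma\subset\R^d$ of finite length, $d\ge2$, lies in a set $\Gamma'$ with $\cH^1(\Gamma')\lec\cH^1(\Gamma)$ in which any two points $x,y$ are joined by a path of length $\lec|x-y|$.
\end{corollary}
\begin{proof}
Let $\Sigma$ be the component of $\tilde\Gamma$ containing $\Gamma$. For $x,y\in\Gamma$, apply Theorem \ref{t:main} with $R=[x,y]$ and $\bG=\mathbb Z/2$. Then $x$ and $y$ lie in one component of $R'$. A continuum of finite length is arcwise connected, so an arc in $\Sigma$ of length $\lec|x-y|$ joins them.

Triangulate $\R^d\setminus\Gamma$ by barycentric subdivision of its Whitney cubes. The simplices have finitely many shapes, and their diameters are comparable to their distances from $\Gamma$. Take all simplices which meet $\Sigma$. Since $\Sigma$ is connected and contains $\Gamma$, their diameters sum to $\lec\cH^1(\Sigma)$. From a point of each, draw a segment to a nearest point of $\Gamma$, and take also the simplices meeting that segment. Their diameters decrease geometrically, so the sum grows by a bounded factor. Let $\Gamma'$ be the union of $\Gamma$ and the edges of all the simplices taken.

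Each $x\in\Gamma'$ is joined to $\Gamma$ in $\Gamma'$ by a path of length $\lec\dist(x,\Gamma)$. An arc in $\Sigma$ with endpoints on $\Gamma$ can be replaced by a path in $\Gamma'$ of comparable length: cut each of its excursions from $\Gamma$ into pieces whose lengths are comparable to their distances from $\Gamma$, and follow the edges of the boundedly many simplices that each piece meets. These two facts give the required path whenever $|x-y|\ge c\,\dist(x,\Gamma)$, for any fixed $c>0$. If $c$ is small and $|x-y|<c\,\dist(x,\Gamma)$, then $x$ and $y$ lie on one edge, or on two edges which meet at an angle $\gec1$.
\end{proof}

\begin{thebibliography}{HVV26}

\bibitem[AS12]{AS} J.~Azzam and R.~Schul, \emph{How to take shortcuts in Euclidean space: making a set into a short quasi-convex set}, Proc. London Math. Soc. \textbf{105} (2012), 367--392. arXiv:0912.1356.

\bibitem[AS18]{AS2} J.~Azzam and R.~Schul, \emph{An Analyst's Traveling Salesman Theorem for sets of dimension larger than one}, Math. Ann. \textbf{370} (2018). arXiv:1609.02892.

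\bibitem[AV21]{AV} J.~Azzam and M.~Villa, \emph{Quantitative comparisons of multiscale geometric properties}, Anal. PDE \textbf{14} (2021). arXiv:1905.00101.

\bibitem[BG19]{BG} Y.~Bartal and L.-A.~Gottlieb, \emph{Near-linear time approximation schemes for Steiner tree and forest in low-dimensional spaces}, arXiv:1904.03611.

\bibitem[Bre97]{Bredon} G.~E.~Bredon, \emph{Sheaf theory}, 2nd ed., Springer, 1997.

\bibitem[Dav04]{David} G.~David, \emph{Hausdorff dimension of uniformly non flat sets with topology}, Publ. Mat. \textbf{48} (2004), 187--225.

\bibitem[DN95]{DN} G.~Das and G.~Narasimhan, \emph{Short cuts in higher dimensional space}, Proc. 7th Canadian Conference on Computational Geometry, 1995, 103--108.

\bibitem[DS91]{DS1} G.~David and S.~Semmes, \emph{Singular integrals and rectifiable sets in $\R^n$: beyond Lipschitz graphs}, Ast\'erisque \textbf{193} (1991).

\bibitem[DS00]{DS} G.~David and S.~Semmes, \emph{Uniform rectifiability and quasiminimizing sets of arbitrary codimension}, Mem. Amer. Math. Soc. \textbf{144} (2000), no.~687.

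\bibitem[EL75]{EL} P.~Erd\H{o}s and L.~Lov\'asz, \emph{Problems and results on $3$-chromatic hypergraphs and some related questions}, Infinite and finite sets, Vol.~II, North-Holland, 1975, 609--627.

\bibitem[ES52]{ES} S.~Eilenberg and N.~Steenrod, \emph{Foundations of algebraic topology}, Princeton University Press, 1952.

\bibitem[FF60]{FF} H.~Federer and W.~H.~Fleming, \emph{Normal and integral currents}, Ann. of Math. \textbf{72} (1960), 458--520.

\bibitem[HVV26]{HVV} M.~Hyde, M.~Villa and I.~Y.~Violo, \emph{Any uniformly rectifiable set is contained in a set with Poincar\'e inequality}, arXiv:2611.03153.

\bibitem[Hyd20]{Hyde} M.~Hyde, \emph{A $d$-dimensional Analyst's Travelling Salesman Theorem for general sets in $\R^n$}, arXiv:2006.16677.

\bibitem[Jon90]{Jones} P.~W.~Jones, \emph{Rectifiable sets and the traveling salesman problem}, Invent. Math. \textbf{102} (1990), 1--15.

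\bibitem[KK92]{KK} C.~Kenyon and R.~Kenyon, \emph{How to take short cuts}, Discrete Comput. Geom. \textbf{8} (1992), 251--264.

\bibitem[NR10]{NR} I.~Newman and Y.~Rabinovich, \emph{Finite volume spaces and sparsification}, arXiv:1002.3541.

\bibitem[Rei60]{Rei} E.~R.~Reifenberg, \emph{Solution of the Plateau problem for $m$-dimensional surfaces of varying topological type}, Acta Math. \textbf{104} (1960), 1--92.

\bibitem[RS98]{RS} S.~B.~Rao and W.~D.~Smith, \emph{Approximating geometrical graphs via ``spanners'' and ``banyans''}, Proc. 30th ACM Symposium on Theory of Computing, 1998, 540--550.

\bibitem[Vil19]{Villa} M.~Villa, \emph{Higher dimensional Jordan curves}, arXiv:1908.10289.

\bibitem[You18]{Young} R.~Young, \emph{Quantitative nonorientability of embedded cycles}, Duke Math. J. \textbf{167} (2018), 41--108. arXiv:1312.0966.

\end{thebibliography}
\end{document}
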